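\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathbf 1}}
\def\a{\alpha}
\def\ep{\varepsilon}

\begin{document}

\title{Sharp Small Ball Asymptotics and Chung's Integral Test\\
for Bifractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B^{H,K}$ be a bifractional Brownian motion in $\R^d$ and let
$\a=HK$. We prove that
\[
\P\Big\{\max_{t\in[0,1]}|B^{H,K}(t)|\le\ep\Big\}\sim
C\,\ep^{d\theta/\a}\exp\big(-\kappa\,\ep^{-1/\a}\big)
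\qquad\hbox{as }\ep\to0,
\]
with an explicit exponent $\theta$. For fractional Brownian motion,
$\theta=\frac12(\a-\frac12)^2$. From this we derive an explicit
integral test which refines Chung's law of the iterated logarithm at
the origin, at infinity and at each fixed positive time. When
$K\ne1$, the test at the origin differs from the test at positive
times.
\end{abstract}

{\sc Running head:} Chung's Integral Test for Bifractional Brownian Motion

{\sc AMS Classification Numbers:} Primary 60G15, 60G17, 60G22.

\section{Introduction}

Chung (1948) determined how small the running maximum of the absolute
value of Brownian motion can be. His result is an integral test, of
which the law of the iterated logarithm (LIL) is the first order
consequence. The LIL needs only the logarithm of the small ball
probability, whereas an explicit test needs the probability itself up
to a bounded factor. For Brownian motion this comes from an
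eigenfunction expansion, which is not available for fractional
processes. In this paper we find the asymptotics of the small ball
probability, and the resulting test, for a class of self-similar
Gaussian processes.

Our main example is the bifractional Brownian motion (bi-fBm)
$B^{H,K}=\{B^{H,K}(t),\,t\in\R_+\}$ of Houdr\'e and Villa (2003). It
is the centered Gaussian process in $\R^d$ whose components are
independent and have covariance
\begin{equation}\label{Eq:cov}
R^{H,K}(s,t)=2^{-K}\Big[(s^{2H}+t^{2H})^K-|t-s|^{2HK}\Big].
\end{equation}
It is self-similar with index $\a=HK$, and $K=1$ gives fractional
Brownian motion (fBm). For $H>0$ let $\overline K(H)$ be the supremum
of those $K$ for which (\ref{Eq:cov}) is a covariance on $\R_+$. Then
$\overline K(H)\le\min\{2,1/H\}$ [Lifshits and Volkova (2015)], with
equality for $H\le1$ [Bardina and Es-Sebaiy (2011)], and
$\overline K(H)\ge1/(2H)$ for $H>1$ [Talarczyk (2020)]. We assume only
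that
\begin{equation}\label{Eq:range}
H>0,\qquad 0<K<\overline K(H).
\end{equation}
This contains the usual range $H\in(0,1)$, $K\in(0,1]$.

In the usual range and for $d=1$, Tudor and Xiao (2007, Theorem 3.1)
proved that
\begin{equation}\label{Eq:TX}
\liminf_{r\to0}\frac{\max_{t\in[0,r]}|B^{H,K}(t)|}
{\big(r/\log\log(1/r)\big)^{\a}}
\end{equation}
is almost surely equal to some positive and finite constant. The known
refinements of such results are of two kinds. The first identifies the
constant in terms of the small ball constant of fBm,
\begin{equation}\label{Eq:LL}
\kappa_{\a,d}=-\lim_{\ep\to0}\ep^{1/\a}\log
\P\Big\{\max_{t\in[0,1]}|B^{\a,1}(t)|\le\ep\Big\},
\end{equation}
whose existence for $d=1$ is due to Li and Linde (1998) and Shao
(2003). Lei and Nualart (2009) decomposed bi-fBm into a multiple of
fBm and a process that is smooth on $(0,\infty)$, which settles the
LIL at positive times. At the origin, Khoshnevisan, Kim and Mueller
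(2023) and Liu and Wang (2025) identified the constant for stochastic
heat equations, which corresponds to $H=1/2$. See Zhang (2026) and Li,
Tong and Wang (2026) for other self-similar processes. The small ball
estimates in all these papers are logarithmic, as in (\ref{Eq:LL}).

The second kind goes back to Talagrand (1996), who gave an integral
test for fBm; see El-Nouty (2011) and Wang and Xiao (2022) for
extensions. The integrand of these tests contains the unknown small
ball probability, so they cannot be evaluated for functions close to
the critical one. To our knowledge, the order of this probability has
not been determined for fBm of any index $\a\ne1/2$. [For the
$L^2$-norm, where spectral methods apply, this was done by Chigansky
and Kleptsyna (2018).]

We prove in Theorem \ref{Th:SB} that, under (\ref{Eq:range}),
\begin{equation}\label{Eq:main}
\P\Big\{\max_{t\in[0,1]}|B^{H,K}(t)|\le\ep\Big\}\sim
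C\,\ep^{d\theta/\a}\exp\big(-\kappa\,\ep^{-1/\a}\big),
\qquad \kappa=2^{(1-K)/(2\a)}\kappa_{\a,d},
\end{equation}
where $0<C<\infty$ and $\theta=\theta_{H,K}$ is given by
(\ref{Eq:theta}) and (\ref{Eq:rho}). In particular,
\[
\theta_{H,1}=\tfrac12\big(H-\tfrac12\big)^2,\qquad
\theta_{1/2,K}=\tfrac1{16}(K^2-1).
\]
Theorem \ref{Th:test} then states that, for nondecreasing $h\ge 1$,
the inequality
$\max_{[0,r]}|B^{H,K}|\le\big(\kappa r/h(|\log r|)\big)^\a$ holds for
arbitrarily small $r$ with probability $0$ or $1$ according as
$\int^\infty h(u)^{1-d\theta}e^{-h(u)}\,du$ converges or diverges. We
do not evaluate $C$, nor $\kappa_{\a,d}$ for $\a\ne1/2$, and we do not
treat the border case $K=\overline K(H)$.

The paper has three further sections. In Section 2 we use the Lamperti
transformation, as Tudor and Xiao did, and represent the process as a
fractional integral of a Brownian motion with drift. In Section 3 we
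treat the Riemann--Liouville process by an approximate renewal
argument and then remove the drift by Girsanov's theorem. The power of
$\ep$ in (\ref{Eq:main}) comes from the It\^o correction in the
Girsanov density. Section 4 contains the integral test.

We write $|\cdot|$ for the Euclidean norm and
$\widehat g(\lambda)=\int e^{-i\lambda u}g(u)\,du$. The letter $c$
stands for a constant in $(0,\infty)$ that may change from line to
line, and $c_{i,1},c_{i,2},\ldots$ are fixed constants of Section $i$.
We always take continuous versions of processes.

\section{A stochastic integral representation}

Fix $\a\in(0,1)$ and put
\[
a=\a+\frac12,\qquad k(t)=\frac{t^{a-1}}{\Gamma(a)}\I_{\{t>0\}},\qquad
f_\a(\lambda)=\frac1{2\cosh(\pi\lambda)\,|\Gamma(1+\a+i\lambda)|^2}.
\]
Let $X=\{X(t),\,t\in\R_+\}$ be a centered Gaussian process in $\R^d$
with i.i.d.\ components which is self-similar with index $\a$. Its
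Lamperti transform $Y(u)=e^{-\a u}X(e^u)$ is stationary. We say that
$X$ belongs to the class ${\cal C}_\a$ if
\begin{equation}\label{Eq:class}
\E\big(Y_1(0)Y_1(u)\big)=
\sigma^2\int_\R e^{i\lambda u}\rho(\lambda)f_\a(\lambda)\,d\lambda,
\end{equation}
where $\sigma>0$, the function $\rho$ is even and strictly positive,
and $\rho-1$ is a Schwartz function. For such a process we define
\begin{equation}\label{Eq:theta}
\theta=\frac1{4\pi}\int_\R\log\rho(\lambda)\,d\lambda.
\end{equation}

\begin{proposition}\label{Prop:class}
Under (\ref{Eq:range}), $B^{H,K}\in{\cal C}_\a$ with $\a=HK$,
$\sigma^2=2^{1-K}\Gamma(1+2\a)\sin(\pi\a)$ and
\begin{equation}\label{Eq:rho}
\rho(\lambda)=\frac{\cosh^2(\pi\lambda)}{\cosh^2(\pi\lambda)-\cos^2(\pi\a)}
-\frac{K\cosh(\pi\lambda)\,
\big|\Gamma(1+\a+i\lambda)\,\Gamma(-\frac K2+\frac{i\lambda}{2H})\big|^2}
{4\pi H\,\Gamma(1-K)\,\Gamma(1+2\a)\sin(\pi\a)}.
\end{equation}
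The last term is zero when $K=1$.
\end{proposition}

\begin{proof}
By (\ref{Eq:range}), $K<2$ and $\a<1$. The covariance of $Y_1$ is
\begin{align*}
r_{H,K}(u)&=\cosh^K(Hu)-\big(2^{2H-1}|\sinh(u/2)|^{2H}\big)^K\\
&=2^{1-K}r_{\a,1}(u)-2^{-K}\big[2\cosh(HKu)-(2\cosh Hu)^K\big].
\end{align*}
Lifshits and Volkova (2015, Section 4) computed the Fourier transforms
of $r_{\a,1}$ and of the expression in square brackets. After division
by $2\pi$ they are, respectively,
\[
\frac{\Gamma(1+2\a)\sin(\pi\a)\cosh^2(\pi\lambda)}
{\cosh^2(\pi\lambda)-\cos^2(\pi\a)}\,f_\a(\lambda)
\quad\hbox{and}\quad
\frac{K\,\Gamma(-\frac K2+\frac{i\lambda}{2H})\,
\Gamma(-\frac K2-\frac{i\lambda}{2H})}{4\pi H\,\Gamma(1-K)}.
\]
The second formula is given there for $0<K<1$. It extends to $0<K<2$
because both sides are analytic in the strip $0<{\rm Re}\,K<2$. This
gives (\ref{Eq:class}) and (\ref{Eq:rho}). By Stirling's formula,
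$\rho-1$ extends analytically to a strip around $\R$ and decays
exponentially there. Hence it is a Schwartz function.

To prove $\rho>0$, choose $K'>K$ such that $r_{H,K'}$ is a covariance.
Put $\nu=K/K'$ and $A(u)=\cosh^{K'}(Hu)$. Since $|r_{H,K'}|\le1\le A$,
\[
r_{H,K}=A^\nu-(A-r_{H,K'})^\nu
=\sum_{n\ge1}\Big|\binom\nu n\Big|\,r_{H,K'}^n\,A^{\nu-n}.
\]
For $s>0$ the Fourier transform of $\cosh^{-s}(Hu)$ is a positive
multiple of $|\Gamma(\frac s2+\frac{i\lambda}{2H})|^2$. So every term
of the series is a covariance whose spectral density is the
convolution of a probability measure with a bounded, continuous,
strictly positive function. The continuous spectral density of
$r_{H,K}$ dominates that of the first term, and thus has no zeros.
\end{proof}

\begin{remark}\label{Rem:theta}
Differentiation in $s$ shows that
\[
\int_\R\log\Big(1+\frac{\cos\pi s}{\cosh\pi\lambda}\Big)d\lambda
=\pi\Big(\frac14-s^2\Big),\qquad 0<s<1.
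\]
Taking $s=\a$ and $s=1-\a$ gives $\theta_{\a,1}=\frac12(\a-\frac12)^2$.
If $H=1/2$, the reflection formula reduces (\ref{Eq:rho}) to
$\cosh(\pi\lambda)/(\cosh(\pi\lambda)+\cos(\pi\a))$, so
$\theta_{1/2,K}=(K^2-1)/16$. In general, (\ref{Eq:rho}) shows that
$\theta_{H,K}-\theta_{HK,1}$ has the sign of $K-1$.
\end{remark}

For the rest of this section let $X\in{\cal C}_\a$ with $\sigma=1$. We
need the classical Wiener--Hopf factorization of $\rho$. Let
${\cal S}_+$ be the set of real functions that vanish on $(-\infty,0)$,
are smooth on $[0,\infty)$, and decay faster than every power together
with all their derivatives. For $g\in{\cal S}_+$, $g'$ means the
derivative on $[0,\infty)$, extended by zero.

\begin{lemma}\label{Lem:WH}
There are $b,b_+\in{\cal S}_+$ such that $|1+\widehat b_+|^2=\rho$,
$b+b*b_+=b_+$ and $b(0)=2\theta$.
\end{lemma}

\begin{proof}
Let $\ell$ be the real even Schwartz function with
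$\widehat\ell=\log\rho$, and let $\ell_+=\ell\I_{[0,\infty)}$. Then
$\ell(0)=2\theta$ and $2\,{\rm Re}\,\widehat\ell_+=\log\rho$. For an
entire function $F(z)=\sum_{n\ge1}\gamma_nz^n$ with real coefficients,
the series $F[\ell_+]=\sum_n\gamma_n\ell_+^{*n}$ converges in each
convolution algebra $L^1(\R_+,(1+u)^qdu)$. We have
$F[\ell_+]=\gamma_1\ell_++\ell_+*F_1[\ell_+]$ with $F_1$ of the same
form, and $(g*y)'=g(0)y+g'*y$ for $g\in{\cal S}_+$. Induction on the
order of the derivative, for all $F$ at once, gives
$F[\ell_+]\in{\cal S}_+$. Also $F[\ell_+](0)=\gamma_1\ell(0)$. Take
$F(z)=e^z-1$ for $b_+$ and $F(z)=1-e^{-z}$ for $b$.
\end{proof}

Let $W$ be a two-sided Brownian motion in $\R^d$, and write
$(\psi*dW)(u)=\int\psi(u-w)\,dW(w)$. Define
\[
\beta=b_+*dW,\qquad dU(u)=dW(u)+\beta(u)\,du.
\]
Then $\psi*dU=(\psi+\psi*b_+)*dW$, which defines the left side for all
$\psi\in L^2(\R)$. Its components are stationary with spectral density
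$|\widehat\psi|^2\rho/(2\pi)$. For $\phi\in L^2(\R_+)$ put
\begin{equation}\label{Eq:xi}
\xi(\phi)=\int_\R e^{w/2}\phi(e^w)\,dU(w).
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{Eq:frame}
(\inf\rho)\,\|\phi\|_2^2\le{\rm Var}\,\xi_1(\phi)\le(\sup\rho)\,\|\phi\|_2^2 .
\end{equation}

\begin{proposition}\label{Prop:rep}
The process $\{\xi(k(t-\cdot)),\,t\ge0\}$ has the law of $X$. Moreover,
$V(u)=e^{-u/2}\xi(\I_{[0,e^u]})$ satisfies
\begin{equation}\label{Eq:V}
dU=dV+\tfrac12V\,du,\qquad \beta=2\theta V+J,\qquad J=b_1*V,
\end{equation}
where $b_1=b'+b/2\in{\cal S}_+$.
\end{proposition}

\begin{proof}
The Lamperti transform of $\xi(k(t-\cdot))$ is $G*dU$, where
\begin{equation}\label{Eq:G}
G(w)=\frac{e^{-w/2}(1-e^{-w})^{a-1}}{\Gamma(a)}\I_{\{w>0\}},\qquad
\widehat G(\lambda)=\frac{\Gamma(\frac12+i\lambda)}{\Gamma(1+\a+i\lambda)}.
\end{equation}
Since $|\widehat G|^2=2\pi f_\a$, the first claim follows. Next,
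$V=e_0*dU$ with $e_0(w)=e^{-w/2}\I_{\{w\ge0\}}$, which gives the first
equation in (\ref{Eq:V}). Finally, $\beta=b*dU$ by Lemma \ref{Lem:WH},
and $b=b(0)e_0+b_1*e_0$.
\end{proof}

\section{Small ball probabilities}

The choice $\rho\equiv1$, $\sigma=1$ gives the law of the
Riemann--Liouville process $W^\a(t)=\int_0^tk(t-s)\,dW(s)$. For
$m\in C(\R_+,\R^d)$ put
\[
p(T;m)=\P\Big\{\max_{[0,T]}|W^\a+m|\le1\Big\},\qquad p(T)=p(T;0).
\]
Li and Linde (1998) showed, for $d=1$, that
$\kappa_0=-\lim_{T\to\infty}T^{-1}\log p(T)$ exists in $(0,\infty)$.
Lemma \ref{Lem:p} below gives this for every $d$. The main result of
this section is the following.

\begin{theorem}\label{Th:SB}
Let $X\in{\cal C}_\a$ and $\kappa=\sigma^{1/\a}\kappa_0$. There is a
constant $C\in(0,\infty)$ such that
\begin{equation}\label{Eq:SB}
\P\Big\{\max_{t\in[0,1]}|X(t)|\le\ep\Big\}\sim
C\,\ep^{d\theta/\a}\exp\big(-\kappa\,\ep^{-1/\a}\big)
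\qquad\hbox{as }\ep\to0.
\end{equation}
\end{theorem}

By Proposition \ref{Prop:class}, the theorem applies to $B^{H,K}$ and
to $B^{\a,1}$, and this yields (\ref{Eq:main}).

We will use four standard facts about a centered Gaussian vector $Z$
in a separable Banach or Fr\'echet space and a closed, convex,
symmetric set $A$; see Bogachev (1998) and Li and Shao (2001).
\begin{itemize}
\item[(G1)] [Anderson] For every $z$, $\P\{Z+sz\in A\}$ is
nonincreasing in $s\ge0$.
\item[(G2)] [Cameron--Martin] If $z$ has Cameron--Martin norm $\|z\|$,
then $\P\{Z+z\in A\}\ge e^{-\|z\|^2/2}\,\P\{Z\in A\}$.
\item[(G3)] [Borell] For a continuous seminorm $N$, the function
$x\mapsto\log\P\{N(Z)\le x\}$ is finite and concave on $(0,\infty)$.
\item[(G4)] [Khatri--\v Sid\'ak] If $Z'$ is real and $(Z,Z')$ is
centered Gaussian, then $\P\{|Z'|>x\mid Z\in A\}\le\P\{|Z'|>x\}$. Thus
conditioning on $\{Z\in A\}$ does not increase the moments of $|Z'|$.
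\end{itemize}

\subsection{An approximate renewal argument}

By a \emph{noise} we mean a centered Gaussian family
$\{\xi(\phi),\,\phi\in L^2(\R_+)\}$ in $\R^d$, linear in $\phi$, with
i.i.d.\ components and ${\rm Var}\,\xi_1(\phi)\le c\|\phi\|_2^2$. Let
$\F_t$ be generated by the $\xi(\phi)$ with $\phi$ supported in
$[0,t]$. The noise is \emph{white after} $\tau$ if its restriction to
$L^2[\tau,\infty)$ is a standard white noise independent of $\F_\tau$.

In this subsection we fix a noise that is white after some $\tau\ge0$,
and we put
\begin{gather*}
X(s)=\xi(k(s-\cdot)),\qquad A_T=\Big\{\max_{[0,T]}|X|\le1\Big\},\\
m_t(s)=\xi\big(\I_{[0,t]}\,k(t+s-\cdot)\big),\qquad s\in\R.
\end{gather*}
For $s\le0$ we have $m_t(s)=X(t+s)$, which vanishes for $s\le-t$. For
$t\ge\tau$, the process $\{X(t+s)-m_t(s),\,s\ge0\}$ is a copy of
$W^\a$ independent of $\F_t$. Therefore, by (G1),
\begin{equation}\label{Eq:Markov}
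\P(A_{t+S}\mid\F_t)=\I_{A_t}\,p(S;m_t)\le\I_{A_t}\,p(S).
\end{equation}
The paths of $m_t$ are smooth on $(0,\infty)$. Computing the
$L^2$-norms of the kernels, we find that, uniformly in $t$,
\begin{equation}\label{Eq:mom}
\E|m_t(s)-m_t(s')|^2\le c|s-s'|^{2\a},\qquad
\E|m_t^{(j)}(s)|^2\le c\,s^{2\a-2j}\quad(s>0,\ j=1,2,3).
\end{equation}

Our aim is to show that, given survival, $m_t$ keeps returning to
states from which survival is almost as likely as from $0$. These
states form the set
\[
\G_\ep=\big\{y+k*g:\ y\in C(\R_+,\R^d),\ |y|\le\ep\I_{[0,2]},\
\|g\|_{L^2(\R_+)}\le\ep\big\}.
\]
It is convex and symmetric. It is also closed in $C(\R_+,\R^d)$, being
the sum of a closed set and a compact set. The notation $m_t\in\G_\ep$
refers to the restriction of $m_t$ to $\R_+$.

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and
$\chi=0$ on $[2,\infty)$. Let
$\widetilde k(s)=s^{1-a}\I_{\{s>0\}}/\Gamma(2-a)$, so that
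$(k*\widetilde k)(s)=s_+$. If $y\in C^2(\R)$ vanishes on $(-\infty,0]$,
then
\begin{equation}\label{Eq:D}
y=k*{\cal D}y,\qquad\hbox{where }\
{\cal D}y=\widetilde k*y''=(\widetilde k*y)''.
\end{equation}

\begin{lemma}\label{Lem:cut}
Let $t\ge0$, $0<\eta\le1$, $\chi_\eta=\chi(\cdot/\eta)$ and
$g={\cal D}((1-\chi_\eta)m_t)$. Almost surely,
$m_t=\chi_\eta m_t+k*g$ and
\[
|g(s)|\le c(\eta)\,(1+s)^{-a}
\Big(\sup_{v\le2}|m_t(v)|+\|m_t\|_{C^2[\eta,3]}\Big),\qquad s\ge0.
\]
In particular $g\in L^2(\R_+)$, because $a>1/2$.
\end{lemma}

\begin{proof}
The identity and the bound for $s\le3$ follow from (\ref{Eq:D}). The
function $(\widetilde k*m_t)(s)=\xi(\I_{[0,t]}(t+s-\cdot)_+)$ is affine
for $s\ge0$. Hence, for $s>3$,
\[
g(s)=-\big(\widetilde k*(\chi_\eta m_t)\big)''(s)
=-\int_{-t}^2\widetilde k''(s-v)\chi_\eta(v)m_t(v)\,dv.
\]
It remains to use $|\widetilde k''(s)|\le c\,s^{-1-a}$.
\end{proof}

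\begin{lemma}\label{Lem:steer}
For each $\ep\in(0,1)$ there are $L\ge2$, $\gamma\in(0,1)$ and events
$F_t\in\F_t$, $F_t\subset A_t$, such that for all $T\ge t\ge\tau$,
\begin{gather}
\P(F_t\mid A_T)\ge1-\ep,\label{Eq:st1}\\
\P\big(A_{t+L}\cap\{m_{t+L}\in\G_\ep\}\mid\F_t\big)\ge\gamma
\quad\hbox{on }F_t.\label{Eq:st2}
\end{gather}
\end{lemma}

\begin{proof}
All constants chosen below are independent of $t$ and $T$. Given
$A_T$, the vector $m_t(0)=X(t)$ lies in the unit ball. Unless it is
zero a.s., regression of $X$ on $X(t)$ and (G1) show that its
conditional density is nonincreasing along rays from the origin. Thus
$\P(|m_t(0)|\le1-2\delta\mid A_T)\ge(1-2\delta)^d\ge1-\ep/3$ for a
small $\delta>0$.

By (\ref{Eq:mom}) and (G4),
$\E(|m_t(s)-m_t(s')|^q\mid A_T)\le c(q)|s-s'|^{\a q}$ for all $q\ge1$.
Kolmogorov's continuity estimate gives $\eta\in(0,1]$ such that
\[
\P\Big(\max_{s\in[0,2\eta]}|m_t(s)-m_t(0)|>\delta\ \Big|\ A_T\Big)\le\ep/3.
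\]
It also bounds $\E(\max_{[0,3]}|m_t|\mid A_T)$. Moreover,
\[
\|m_t\|_{C^2[\eta,3]}\le\max_{[0,3]}|m_t|
+c\sum_{j=1}^3\int_\eta^3|m_t^{(j)}(s)|\,ds,
\]
so by (\ref{Eq:mom}) and (G4) this norm has bounded conditional mean.
Hence (\ref{Eq:st1}) holds for
\[
F_t=A_t\cap\Big\{\max_{[0,2\eta]}|m_t|\le1-\delta,\
\|m_t\|_{C^2[\eta,3]}\le c_{3,1}\Big\}
\]
if $c_{3,1}$ is large. On $F_t$, the function $g$ of Lemma
\ref{Lem:cut} satisfies $|g(s)|\le c(1+s)^{-a}$. So
$\|g\|_2\le c_{3,2}$, and we can fix $L\ge2$ such that
$\|g\I_{(L,\infty)}\|_2\le\ep/2$ on $F_t$.

The process $Z(s)=\xi(\I_{[t,t+L]}k(t+s-\cdot))$, $s\ge0$, is
independent of $\F_t$, and its law does not depend on $t$. Consider
the closed, convex, symmetric set
\[
{\cal E}=\Big\{y\in C(\R_+,\R^d):\ \max_{[0,L]}|y|\le\delta,\
y(L+\cdot)\in\G_{\ep/2}\Big\}.
\]
Lemma \ref{Lem:cut}, applied to white noise at time $L$, gives
$Z(L+\cdot)=\chi Z(L+\cdot)+k*g^\circ$. The pair
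$(Z|_{[0,L+2]},g^\circ)$ is a centered Gaussian vector in
$C[0,L+2]\times L^2(\R_+)$. By (G3) it lies in any given neighborhood
of zero with positive probability. Hence $\P\{Z\in{\cal E}\}>0$.

For $s\ge0$ we have
\[
m_{t+L}(s-L)=m_t(s)+Z(s)
=\chi_\eta(s)m_t(s)+\big(k*(g\I_{(L,\infty)})\big)(s)+\widetilde Z(s),
\]
where $\widetilde Z=Z+k*(g\I_{[0,L]})$. On $F_t$ the first term on the
right is bounded by $1-\delta$ and vanishes for $s\ge L$. The second
term vanishes for $s\le L$, and its shift by $L$ belongs to
$\G_{\ep/2}$. So on $F_t$ the event $\{\widetilde Z\in{\cal E}\}$
implies both $A_{t+L}$ and $m_{t+L}\in\G_\ep$. Since $g$ is
$\F_t$-measurable, (G2) gives (\ref{Eq:st2}) with
$\gamma=\exp(-c_{3,2}^2/2)\,\P\{Z\in{\cal E}\}$.
\end{proof}

The next lemma concerns $W^\a$ alone. Its proof uses the
submultiplicativity of $p$, as in Li and Linde (1998), and the
concavity (G3), which Talagrand (1996) used to control the variation
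of the small ball function.

\begin{lemma}\label{Lem:p}
\begin{itemize}
\item[(i)] There is a function $\omega$, with $\omega(\ep)\to0$ as
$\ep\to0$, such that $p(S;m)\ge(1-\omega(\ep))p(S)$ for all $S\ge2$
and $m\in\G_\ep$.
\item[(ii)] There is $\kappa_0\in(0,\infty)$ such that
$1\le e^{\kappa_0T}p(T)\le c$ for all $T\ge0$.
\item[(iii)] For every $s>0$, $p(T+s)/p(T)\to e^{-\kappa_0s}$ as
$T\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We take $\tau=0$, so that $\P(A_T)=p(T)$, and write
$M(T)=\max_{[0,T]}|X|$.

(i) Lemma \ref{Lem:steer} with $\ep=1/2$ and $T=t$ gives
$p(t+2)\ge p(t+L)\ge c\,p(t)$. For $m\in\G_\ep$, (G2) and
(\ref{Eq:Markov}) yield
\begin{align*}
p(S;m)&\ge e^{-\ep^2/2}\,\P\{M(2)\le1-\ep,\ M(S)\le1\}\\
&\ge e^{-\ep^2/2}\big[p(S)-\P\{1-\ep<M(2)\le1\}\,p(S-2)\big].
\end{align*}
Here $p(S-2)\le c\,p(S)$, and $M(2)$ has no atom at $1$ by (G3).

(ii) By (\ref{Eq:Markov}), $p(t+S)\le p(t)p(S)$. Also $p(1)<1$. Hence
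$\kappa_0=-\lim T^{-1}\log p(T)$ exists in $(0,\infty]$, and
$p(T)\ge e^{-\kappa_0T}$ for $T>0$. Now fix $\ep\le1/2$ with
$\omega(\ep)\le1/2$. By (\ref{Eq:Markov}), (i) and Lemma
\ref{Lem:steer}, for $S\ge2$,
\[
p(t+S)\ge p(t+L+S)\ge
\tfrac12\,p(S)\,\P\big(A_{t+L}\cap\{m_{t+L}\in\G_\ep\}\big)
\ge\tfrac\gamma4\,p(t)p(S).
\]
Thus $\frac\gamma4p(nT)\ge(\frac\gamma4p(T))^n$ for $T\ge2$. Letting
$n\to\infty$, we get $\frac\gamma4p(T)\le e^{-\kappa_0T}$, and in
particular $\kappa_0<\infty$.

(iii) By self-similarity and (G3), $\log p(T)$ is a concave function
of $T^{-\a}$. So the slope
\[
\Delta(T_1,T_2)=\frac{\log p(T_1)-\log p(T_2)}{T_1^{-\a}-T_2^{-\a}}
\]
is nondecreasing in each variable. For large $T$ this gives
\[
\Delta(T-\sqrt T,T)\le\Delta(T,T+s)\le\Delta(T,T+\sqrt T).
\]
By (ii), both outer terms are asymptotic to $\kappa_0T^{1+\a}/\a$.
Since $T^{-\a}-(T+s)^{-\a}\sim\a sT^{-1-\a}$, (iii) follows.
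\end{proof}

\begin{proposition}\label{Prop:renew}
For every noise that is white after some $\tau\ge0$, the limit
$\lim_{T\to\infty}e^{\kappa_0T}\P(A_T)$ exists in $(0,\infty)$.
\end{proposition}

\begin{proof}
Let $\ep<1/3$ satisfy $\omega(\ep)\le1/2$. Take $L,\gamma,F_t$ from
Lemma \ref{Lem:steer}, and choose $n$ with $(1-\gamma/2)^{n/2}\le\ep$.
For $t\ge\tau$ put
\[
t_j=t+jL,\qquad E_j=A_{t_j}\cap\{m_{t_j}\in\G_\ep\},\qquad
\nu=\inf\{j\ge1:\ E_j\hbox{ occurs}\}.
\]
Let $S\ge nL+2$ and $\P^*=\P(\,\cdot\mid A_{t+S})$. For $0\le j<n$ we
use Bayes' formula, (\ref{Eq:Markov}), (\ref{Eq:st2}), Lemma
\ref{Lem:p}(i) and the monotonicity of $p$. They show that,
$\P^*$-a.s.\ on $F_{t_j}$,
\[
\P^*(E_{j+1}\mid\F_{t_j})
=\frac{\E\big[\I_{E_{j+1}}\,p(S-(j+1)L;m_{t_{j+1}})\mid\F_{t_j}\big]}
{p(S-jL;m_{t_j})}\ge\frac\gamma2.
\]
Let $\Sigma_j=\sum_{0\le i<j}\I_{F_{t_i}}$. Then
$(1-\gamma/2)^{-\Sigma_j}\I_{\{\nu>j\}}$, $0\le j\le n$, is a
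$\P^*$-supermartingale starting from $1$. Hence
$\P^*\{\nu>n,\ \Sigma_n\ge n/2\}\le\ep$. By (\ref{Eq:st1}) and Markov's
inequality, $\P^*\{\Sigma_n<n/2\}\le2\ep$. Thus
$\P^*\{\nu\le n\}\ge1-3\ep$, that is,
\[
(1-3\ep)\,\P(A_{t+S})\le
\sum_{j=1}^n\E\big[\I_{\{\nu=j\}}\,p(S-jL;m_{t_j})\big]\le\P(A_{t+S}).
\]
The number $\Lambda_\ep(t)=\sum_{j=1}^ne^{\kappa_0jL}\P\{\nu=j\}$ does
not depend on $S$. By (G1) and Lemma \ref{Lem:p}(i) and (iii), there is
$S_\ep$, independent of $t$, such that
\[
(1-\ep)(1-\omega(\ep))\,\Lambda_\ep(t)\le\frac{\P(A_{t+S})}{p(S)}
\le\frac{1+\ep}{1-3\ep}\,\Lambda_\ep(t)
\qquad(t\ge\tau,\ S\ge S_\ep).
\]
As $\ep$ is arbitrarily small, Cauchy's criterion shows that
\begin{equation}\label{Eq:unif}
\log\frac{\P(A_{t+S})}{p(S)}\ \hbox{ has a finite limit as $S\to\infty$,
uniformly in $t\ge\tau$.}
\end{equation}

Apply this first to white noise. The limit is then $-\kappa_0t$ by
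Lemma \ref{Lem:p}(iii). So $l(T)=\kappa_0T+\log p(T)$ satisfies
$\sup_{t\ge0}|l(t+S)-l(S)|\to0$ as $S\to\infty$, and $l$ has a finite
limit. For a general noise, combine this with (\ref{Eq:unif}) at
$t=\tau$.
\end{proof}

We also need to know that confining $X$ makes the noise small on large
scales.

\begin{lemma}\label{Lem:V}
Let $V(u)=e^{-u/2}\xi(\I_{[0,e^u]})$ and $\mu=\a/(2+2\a)$. For
$u\le\log T$ and $q\ge1$,
\[
\big[\E\big(|V(u)|^q\mid A_T\big)\big]^{1/q}\le
c\sqrt q\,\min\{1,e^{-\mu u}\}.
\]
Here $c$ depends only on $\a$, $d$ and the constant in the definition
of a noise.
\end{lemma}

\begin{proof}
For $u\le0$ this follows from (G4). Let $t=e^u\in[1,T]$,
$r=t^{1/(1+\a)}$ and $\phi=1-\chi(\cdot/r)$. The function
${\cal D}(1-\chi)$ is continuous and equals
$-\int\widetilde k'(s-v)\chi'(v)\,dv$ for $s\ge3$, so it is bounded. By
scaling, $|{\cal D}\phi|\le c\,r^{-a}$. From (\ref{Eq:D}),
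\[
\xi(\phi(t-\cdot))=\int_0^tX(v)\,{\cal D}\phi(t-v)\,dv.
\]
On $A_T$ this has modulus at most $c\,tr^{-a}=c\sqrt r$. Also
$\|\I_{[0,t]}-\phi(t-\cdot)\|_{L^2(\R_+)}\le\sqrt{2r}$. By (G4), the
conditional $L^q$-norm of $\xi(\I_{[0,t]})$ is therefore at most
$c\sqrt{qr}=c\sqrt q\,t^{1/2-\mu}$.
\end{proof}

\subsection{Removing the drift}

\begin{proof}[Proof of Theorem \ref{Th:SB}]
By scaling and Proposition \ref{Prop:rep}, we may assume that
$\sigma=1$ and $X(t)=\xi(k(t-\cdot))$, with $\xi$ given by
(\ref{Eq:xi}). Put $A_T=\{\max_{[0,T]}|X|\le1\}$. The left side of
(\ref{Eq:SB}) equals $\P(A_T)$ for $T=\ep^{-1/\a}$. So we must show
that $T^{d\theta}e^{\kappa_0T}\P(A_T)$ has a limit in $(0,\infty)$.

Let $1\le u_0<u_1$, $\tau=e^{u_0}$ and $T=e^{u_1}$. Define
\[
\frac{d\widetilde\P}{d\P}=\exp\Big(-\int_{u_0}^{u_1}\beta\cdot dW
-\frac12\int_{u_0}^{u_1}|\beta|^2du\Big).
\]
The process $\beta$ is stationary, Gaussian, and adapted to the
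filtration generated by the past increments of $W$. By Jensen's
inequality, Novikov's condition holds on all sufficiently short
intervals, so $\widetilde\P$ is a probability measure [Karatzas and
Shreve (1991), Corollary 3.5.14]. It agrees with $\P$ on the past at
time $u_0$. By Girsanov's theorem, under $\widetilde\P$ the increments
of $U$ on $[u_0,u_1]$ are Brownian and independent of that past.

Consequently, under $\widetilde\P$ the restriction of $\xi$ to
$L^2[0,T]$ is distributed as the restriction of the noise
\[
\phi\mapsto\xi(\phi\I_{[0,\tau]})+\int_\tau^\infty\phi\,dW',
\]
where $W'$ is an independent Brownian motion. This noise is white
after $\tau$ and does not depend on $T$. Its variance constant is at
most $\sup\rho$. By Proposition \ref{Prop:renew},
\begin{equation}\label{Eq:tilde}
\lim_{T\to\infty}e^{\kappa_0T}\,\widetilde\P(A_T)=C_\tau\in(0,\infty).
\end{equation}

Now we use (\ref{Eq:V}). The process $J$ is continuously
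differentiable, with $J'=b_1(0)V+b_1'*V$. It\^o's formula gives
$2V\cdot dV=d|V|^2-d\cdot du$. Therefore
\[
\log\frac{d\P}{d\widetilde\P}
=\int_{u_0}^{u_1}\beta\cdot dU-\frac12\int_{u_0}^{u_1}|\beta|^2du
=-d\theta\,(u_1-u_0)+Q,
\]
where
\[
Q=\Big[\theta|V|^2+J\cdot V\Big]_{u_0}^{u_1}
+\int_{u_0}^{u_1}\Big(\frac12\beta\cdot V-J'\cdot V-\frac12|\beta|^2\Big)du.
\]
It follows that
\begin{equation}\label{Eq:Gir}
\P(A_T)=(T/\tau)^{-d\theta}\;\widetilde\P(A_T)\;
\widetilde\E\big(e^Q\mid A_T\big).
\end{equation}

Let $\|\cdot\|_q$ be the $L^q$-norm under
$\widetilde\P(\,\cdot\mid A_T)$. For $g\in{\cal S}_+$ and
$1\le u\le u_1$, Lemma \ref{Lem:V} and Minkowski's inequality give
\[
\|(g*V)(u)\|_q\le c\sqrt q\int_0^\infty|g(w)|\min\{1,e^{-\mu(u-w)}\}\,dw
\le c\sqrt q/u.
\]
So each of $V(u)$, $J(u)$, $J'(u)$ and $\beta(u)$ has $L^q$-norm at
most $c\sqrt q/u$. By the Cauchy--Schwarz inequality,
$\|Q\|_q\le c\,q/u_0$, with $c$ independent of $q$, $u_0$ and $u_1$.
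For large $u_0$ and all $u_1>u_0$ we obtain
\[
\big|\widetilde\E(e^Q\mid A_T)-1\big|\le
\sum_{q\ge1}\frac{(cq/u_0)^q}{q!}\le\frac{c_{3,3}}{u_0}.
\]
By (\ref{Eq:tilde}) and (\ref{Eq:Gir}), the lower and upper limits of
$T^{d\theta}e^{\kappa_0T}\P(A_T)$ both lie between the numbers
$\tau^{d\theta}C_\tau(1\pm c_{3,3}/u_0)$. They are therefore positive
and finite. Letting $u_0\to\infty$ shows that their ratio is $1$.
\end{proof}

\begin{remark}
The factor $T^{-\theta}$ is the leading term of the inverse square
root of a Wiener--Hopf determinant with symbol $\rho$ on an interval
of length $\log T$; compare Kac (1954). For $d=1$ the power in
(\ref{Eq:SB}) is $\ep^0$ for $W^\a$ and $\ep^{(2H-1)^2/(8H)}$ for fBm.
It is $\ep^{-3/16}$ for $B^{1/2,1/2}$, which is a multiple of the
solution of the linear stochastic heat equation at a fixed site.
\end{remark}

\section{Chung's integral test}

For a nondecreasing function $h:\R_+\to[1,\infty)$ and
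$\vartheta\in\R$, put
\[
{\cal I}(h,\vartheta)=\int_0^\infty h(u)^{1-d\vartheta}e^{-h(u)}\,du.
\]
For Brownian motion in $\R$ the next theorem is Chung's test. For fBm
in $\R$ at infinity, it is the explicit form of the criterion of
Talagrand (1996). The proof uses a second moment argument, as is usual
for such tests.

\begin{theorem}\label{Th:test}
Let $X\in{\cal C}_\a$, for instance $X=B^{H,K}$ under
(\ref{Eq:range}), and let $\kappa$ and $\theta$ be as in Theorem
\ref{Th:SB}. Let $h:\R_+\to[1,\infty)$ be nondecreasing.
\begin{itemize}
\item[(i)] We have
\[
\P\bigg\{\max_{t\in[0,r]}|X(t)|\le
\Big(\frac{\kappa r}{h(|\log r|)}\Big)^{\a}\ \hbox{ i.o.\ as }r\to0\bigg\}
=\begin{cases}0&\hbox{if }\ {\cal I}(h,\theta)<\infty,\\
1&\hbox{if }\ {\cal I}(h,\theta)=\infty.\end{cases}
\]
The same holds as $r\to\infty$.
\item[(ii)] For each $t_0>0$, the statement for $r\to0$ holds with
$X(t)$ replaced by $X(t_0+t)-X(t_0)$ and $\theta$ replaced by
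$\frac12(\a-\frac12)^2$.
\end{itemize}
\end{theorem}

We again take $\sigma=1$ and use the representation of Section 2. Put
\[
N(u)=e^{-\a u}\max_{[0,e^u]}|X|=\sup_{w\le u}e^{\a(w-u)}|Y(w)|,\qquad
\zeta(u)=\kappa N(u)^{-1/\a}.
\]
These processes are stationary. For $r=e^u$, the inequality in (i)
reads $\zeta(u)\ge h(|u|)$. By Theorem \ref{Th:SB},
\begin{equation}\label{Eq:Pi}
\Pi(x):=\P\{\zeta(0)\ge x\}\sim c\,x^{-d\theta}e^{-x}
\qquad\hbox{as }x\to\infty.
\end{equation}
We write $\Psi(x)=x^{1-d\theta}e^{-x}$, which is decreasing for large
$x$. Two lemmas control the dependence in $\zeta$.

\begin{lemma}\label{Lem:two}
There is $c_{4,1}>0$ such that for all $x>0$ and $v\ge0$,
\[
\P\{\zeta(0)\ge x,\ \zeta(v)\ge x\}\le
c\,\Pi(x)\exp\big(-c_{4,1}\,x\min\{v,1\}\big).
\]
\end{lemma}

\begin{proof}
If $s<t$ and $\phi$ is supported in $[0,s]$, then
$\|k(t-\cdot)-\phi\|_2^2\ge c(t-s)^{2\a}$. Hence (\ref{Eq:frame}) gives
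the local nondeterminism bound
${\rm Var}(X_1(t)\mid X(s'),\,s'\le s)\ge c(t-s)^{2\a}$.

Let $\ep=(\kappa e^v/x)^\a$. On $\{\zeta(v)\ge x\}$ we have
$|X(1+j\ep^{1/\a})|\le\ep$ for $1\le j\le(1-e^{-v})x/\kappa$. By the
variance bound and (G1), the $j$-th of these events has conditional
probability at most $e^{-c}$, given $X$ up to time $1+(j-1)\ep^{1/\a}$.
Since $\zeta(0)$ is determined by $X$ on $[0,1]$, successive
conditioning proves the lemma.
\end{proof}

\begin{lemma}\label{Lem:loc}
For $D\ge1$ there is a stationary process $N_D$ such that $N_D(u)$
depends only on the increments of $W$ in $[u-3D,u]$, and
$\E|N(u)-N_D(u)|\le c(q)D^{-q}$ for every $q>0$.
\end{lemma}

\begin{proof}
We have $Y=G_1*dW$, where $G_1=G+G*b_+$ and $G$ is given by
(\ref{Eq:G}). The function $G_1$ is $C^1$ on $(0,\infty)$, and $G_1$
and $G_1'$ decay faster than every power. Put
\[
Y_D=\big(\chi(\cdot/D)G_1\big)*dW,\qquad
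N_D(u)=\max_{u-D\le w\le u}e^{\a(w-u)}|Y_D(w)|.
\]
The kernel of $Y-Y_D$ and its derivative have $L^2$-norms $O(D^{-q})$
for every $q$. Therefore
\begin{align*}
\E|N(u)-N_D(u)|&\le e^{-\a D}\,\E N(0)+\E\max_{[0,D]}|Y-Y_D|\\
&\le c\,e^{-\a D}+\E|(Y-Y_D)(0)|+D\,\E|(Y-Y_D)'(0)|
\end{align*}
is also $O(D^{-q})$ for every $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:test}]
We treat $r\to0$ and $r\to\infty$ together. In what follows, $\pm$ is
the corresponding sign of $u=\log r$.

Suppose first that ${\cal I}(h,\theta)<\infty$. Then $h(u)\to\infty$
and $\sum_n\Psi(h(n))<\infty$. The running maximum is nondecreasing,
so $\zeta(u-v)\ge e^{-v}\zeta(u)$ for $v\ge0$. If $\zeta(u)\ge x$, it
follows that $\zeta\ge xe^{-1/x}\ge x-1$ at the nearest point of
$x^{-1}{\mathbb Z}$ to the left of $u$. For an interval $I$ of length
one and large $x$, (\ref{Eq:Pi}) gives
\[
\P\Big\{\max_I\zeta\ge x\Big\}\le(x+2)\,\Pi(x-1)\le c\,\Psi(x).
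\]
Take $I=\pm[n,n+1]$ and $x=h(n)$, and apply the Borel--Cantelli lemma.

Suppose now that ${\cal I}(h,\theta)=\infty$. Put
\[
I_n=\pm[2^n,\,3\cdot2^{n-1}],\qquad x_n=\max\{h(2^{n+1}),\,n/2\},\qquad
{\cal N}=\{n\ge1:\ x_n\le n\}.
\]
We claim that
\begin{equation}\label{Eq:div}
\sum_{n\in{\cal N}}\min\{1,\,2^n\Psi(x_n)\}=\infty.
\end{equation}
This is clear if $x_n=n/2$ infinitely often, since $\log2>1/2$.
Otherwise $x_n=h(2^{n+1})$ for all large $n$, and
$\sum_n2^n\Psi(x_n)=\infty$ by Cauchy's condensation test. The terms
with $x_n>n$ have a finite sum, so (\ref{Eq:div}) holds again.

Fix $0<\delta<\min\{c_{4,1},1/2\}$. For large $n\in{\cal N}$ write
$x=x_n$ and $D=e^{\delta x}$, and define
\[
E_n(u)=\Big\{N_D(u)\le\Big(\frac\kappa{x+1}\Big)^\a\Big\},\qquad
\Omega_n(u)=\big\{|N(u)-N_D(u)|>e^{-x}\big\}.
\]
By Lemma \ref{Lem:loc} and Markov's inequality,
$\P(\Omega_n(u))\le e^{-3x}$. Outside $\Omega_n(u)$ we have
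\begin{equation}\label{Eq:sand}
\zeta(u)\ge x+2\ \Longrightarrow\ E_n(u)\ \Longrightarrow\ \zeta(u)\ge x.
\end{equation}
In particular $\P(E_n(u))\ge c\,\Pi(x)$. Let $Z_n$ be the number of
points $u\in I_n\cap x^{-1}{\mathbb Z}$ for which $E_n(u)$ occurs. Then
$\E Z_n\ge c\,2^n\Psi(x)$.

The events $E_n(u)$ and $E_n(u+v)$ are independent if $v>3D$. For
closer pairs, (\ref{Eq:sand}), Lemma \ref{Lem:two} and the choice of
$\delta$ give
\begin{align*}
\sum_{0\le j\le3Dx}\P\big(E_n(u)\cap E_n(u+j/x)\big)
&\le\sum_{0\le j\le3Dx}
\Big(c\,\Pi(x)e^{-c_{4,1}\min\{j,x\}}+2e^{-3x}\Big)\\
&\le c\,\Pi(x).
\end{align*}
Hence ${\rm Var}\,Z_n\le c\,\E Z_n$, and
\[
\P\{Z_n>0\}\ge\frac{(\E Z_n)^2}{\E Z_n^2}\ge c\min\{1,\,2^n\Psi(x_n)\}.
\]

The variable $Z_n$ depends only on the increments of $W$ within
distance $3e^{\delta n}=o(2^n)$ of $I_n$. So the $Z_n$, for large
$n\in{\cal N}$, are independent. By (\ref{Eq:div}), almost surely
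$Z_n>0$ for infinitely many $n\in{\cal N}$. The probability that
$\Omega_n(u)$ occurs at some grid point of $I_n$ is at most
$n2^ne^{-3n/2}$, which is summable. By (\ref{Eq:sand}), almost surely
there are infinitely many $n$ with $\zeta(u)\ge x_n\ge h(|u|)$ for some
$u\in I_n$. This proves (i).

For (ii) we compare $X$ with fBm, following the idea of Lei and
Nualart (2009). Let $X^\circ$ be the multiple of fBm of index $\a$ that
has $\sigma=1$, and let $\rho^\circ$ be its function in
(\ref{Eq:class}). Construct the Lamperti transforms of $X$ and
$X^\circ$ from the same white noise in their spectral representations.
The components of the difference have spectral density
$(\sqrt\rho-\sqrt{\rho^\circ})^2f_\a$, which has moments of all orders.
Thus $X-X^\circ$ is almost surely $C^1$ on $(0,\infty)$.

Let $M(r)=\max_{t\in[0,r]}|X(t_0+t)-X(t_0)|$, and define $M^\circ(r)$
in the same way from $X^\circ$. Since $X^\circ$ has stationary
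increments, (i) applies to $M^\circ$, with the same $\kappa$ and with
exponent $\frac12(\a-\frac12)^2$. In particular
$M^\circ(r)\ge(\kappa r/|\log r|)^\a$ for all small $r$. As
$M(r)=M^\circ(r)+O(r)$, almost surely
\[
\kappa rM(r)^{-1/\a}-\kappa rM^\circ(r)^{-1/\a}
=O\big(r^{1-\a}|\log r|^{1+\a}\big)\longrightarrow0.
\]
Convergence of ${\cal I}(h,\vartheta)$ is unchanged when $h$ is
replaced by $h+1$ or by $\max\{h-1,1\}$. So the test for $M^\circ$
implies the test for $M$.
\end{proof}

\begin{corollary}\label{Cor:LIL}
Assume (\ref{Eq:range}). Let $\kappa=2^{(1-K)/(2\a)}\kappa_{\a,d}$ and
$M_{t_0}(r)=\max_{t\in[0,r]}|B^{H,K}(t_0+t)-B^{H,K}(t_0)|$. For each
$t_0\ge0$, almost surely,
\begin{equation}\label{Eq:second}
\limsup_{r\to0}
\frac{\kappa\,r\,M_{t_0}(r)^{-1/\a}-\log\log(1/r)}{\log\log\log(1/r)}
=\begin{cases}
2-d\,\theta_{H,K}&\hbox{if }\ t_0=0,\\[2pt]
2-\frac d2\big(\a-\frac12\big)^2&\hbox{if }\ t_0>0.
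\end{cases}
\end{equation}
In particular, the lower limit (\ref{Eq:TX}) equals
$2^{(1-K)/2}\kappa_{\a,d}^{\,\a}$ almost surely.
\end{corollary}

\begin{proof}
Apply Theorem \ref{Th:test} with $h(u)=\log u+s\log\log u$ for large
$u$. For this function, ${\cal I}(h,\vartheta)<\infty$ if and only if
$s>2-d\vartheta$.
\end{proof}

\begin{remark}
By Remark \ref{Rem:theta}, the two values in (\ref{Eq:second}) are
equal only if $K=1$. When $d=1$ and $HK=1/2$, the test is completely
explicit, with $\kappa=2^{1-K}\pi^2/8$. Tudor and Xiao (2007) observed
that bi-fBm and Brownian motion then obey Chung's LIL in the same
form. Theorem \ref{Th:test} shows that $2^{(K-1)/2}B^{H,K}$ satisfies
exactly the Brownian integral test at each $t_0>0$, but a different
test at the origin unless $K=1$.
\end{remark}

\end{document}
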